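\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\title{Polynomial growth of Hecke fields at a fixed level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
We prove that the coefficient fields of newforms of a fixed level grow at least like a power of the weight, along a set of weights of positive density. For every $\varepsilon>0$ and almost all $k\equiv 4,6 \bmod 8$, there is a newform in $S_k(\Gamma_0(8))$ whose coefficient field has degree at least $k^{1/3-\varepsilon}$. This is deduced from an explicit lower bound for ramification at $2$, which holds for every weight in these two classes.
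\end{abstract}
\maketitle

\section{Introduction}

\subsection{The main theorem}

Let $f=\sum a_n(f)q^n$ be a newform of weight $k$, and let $K_f$ be the number field generated by its coefficients. Maeda's conjecture \cite{HM} says that the newforms of level one and weight $k$ form a single Galois orbit. Its extension by Tsaknias \cite{Tsa} (see also \cite{DPT}) says that at any fixed level the number of non-CM orbits is eventually constant in $k$. The largest degree $[K_f:\Q]$ at a fixed level should therefore grow linearly with $k$.

Most of what has been proved concerns a fixed weight and a growing level. Serre \cite{Ser} showed by equidistribution that the degrees are then unbounded, and this was made quantitative in \cite{Roy,MS,BPR,SZ}. These arguments use that $a_p(f)$ is an algebraic integer whose conjugates are small, and they degenerate as $k$ grows. For instance, the bound of \cite[Theorem 2]{BPR} carries a factor $1/(k-1)$. The arguments by congruences in \cite{DJR,BM,LS} also need the level to grow, as do those which find cyclotomic subfields of $K_f$ \cite{Bru,FG}.

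Here we fix the level to be $8$ and show that the weight by itself forces ramification in $K_f$. Define
\[
\varphi(N)=\begin{cases} N/2 & \text{if } N\equiv 0 \bmod 2,\\ (N+3)/4 & \text{if } N\equiv 1\bmod 4,\\ (N-3)/4 & \text{if } N\equiv 3 \bmod 4.\end{cases}
\]
For $N\geq1$ the sequence $N,\varphi(N),\varphi^2(N),\dots$ decreases until it reaches $1$ or $3$, and we stop it there. Let $h(N)$ be the number of its even terms. Our main result is the following.

\begin{theorem}\label{Intro1}
Let $k\equiv 4$ or $6 \bmod 8$ be positive. There exist a newform $f\in S_k(\Gamma_0(8))$ and a prime of $\Q(a_3(f))$ above $2$ whose ramification index is divisible by $2^{h(\lfloor k/4\rfloor)}$.
\end{theorem}

The proof combines two classical techniques:
\begin{itemize}
\item[--] the calculation of Hecke operators on a definite quaternion algebra, which goes back to Brandt and Eichler, and which was used with the Hurwitz quaternions to study $p$-adic slopes in \cite{Jac};
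\item[--] Dwork's descent of a $p$-adic differential equation along $x\mapsto x^p$ (see \cite{CD}).
\end{itemize}
The first lets us detect eigenvalues of $T_3$ by the absence of logarithms in the solutions of a second order equation with exponents $0$ and $N=\lfloor k/4\rfloor$. The second replaces this equation by one with exponents $0$ and $\varphi(N)$. We construct the descent directly, so no theory of $p$-adic differential equations is assumed.

The new point is that the descent can be calculated modulo $4$ for both parities of $N$ (Propositions \ref{Even} and \ref{Odd}), and that this precision is enough to repeat it any number of times. One coefficient of the equation has valuation slightly less than $4/3$. Its distance from $4/3$ is halved by the descent when $N$ is even, and is unchanged when $N$ is odd. All the coefficients lie in the $2$-adic field generated by the eigenvalue and $2^{1/3}$, so this field must be highly ramified.

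\subsection{Degrees of Hecke fields}

For a typical integer, $h(N)$ is close to $\frac13\log_2N$. This gives:

\begin{theorem}\label{Intro2}
For every $\varepsilon>0$ there is $c>0$ with the following property. For all but $O_\varepsilon(X^{1-c})$ of the weights $k\leq X$ with $k\equiv4,6\bmod 8$, there is a newform $f\in S_k(\Gamma_0(8))$ such that
\[ [K_f:\Q]\geq k^{1/3-\varepsilon}. \]
\end{theorem}

We know of no earlier lower bound by a power of $k$, at any fixed level, for a set of weights of positive density. The result still falls short of the conjecture: the expected exponent is $1$, there should be no exceptional set, and we do not treat $k\equiv 0,2\bmod 8$.

\section{Differential Equations}

\subsection{Apparent singularities}

Let $v$ be the valuation of $\C_2$ with $v(2)=1$. Let $\cO$ be its valuation ring and $\fm$ the maximal ideal, and fix $\pi$ with $\pi^3=2$. For a variable $x$ we write $\theta_x=x\,d/dx$.

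Let $N$ be a nonzero integer and let $A,B\in x\C_2[[x]]$. A nonzero solution $u\in\C_2((x))$ of
\[ \theta_x(\theta_x-N)u=(A\theta_x+B)u \]
has order $0$ or $N$, so the solutions form a space of dimension at most $2$.

\begin{definition}
The equation is \emph{apparent} if this space has dimension $2$. For $Q=\sum_{c\geq1}Q_c\omega^c\in\C_2[[\omega]]$, we denote by $E(N,Q)$ the equation
\[ 4\theta_\omega(\theta_\omega-N)u=Qu. \]
\end{definition}

The substitution $u=\omega^Nu'$ turns $E(N,Q)$ into $E(-N,Q)$. Solving for the first coefficients of $u=1+\cdots$ shows that
\begin{equation}\label{Small}
\begin{aligned}
E(1,Q)\text{ is apparent}&\iff Q_1=0,\\
E(3,Q)\text{ is apparent}&\iff (Q_1/4)^3-Q_2(Q_1/4)+Q_3=0.
\end{aligned}
\end{equation}

\subsection{Elimination}\label{Elim}

Let $R$ be a $2$-adically complete ring without $2$-torsion, and let $M$ be a nonzero even integer. Put
\[ \omega=\sigma^2,\qquad \Theta=\theta_\sigma=2\theta_\omega,\qquad \nu=M/2,\qquad \nabla=\Theta-\nu, \]
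so that $\Theta(\Theta-M)=\nabla^2-\nu^2$. For a series $A$ in $\sigma$ we write $\dot A=\sigma\,dA/d\sigma$.

Let $\cD$ be the ring of series $\sum_{c\geq0}\omega^cp_c(\Theta)$ with $p_c\in R[[\Theta]]$, subject to $p(\Theta)\omega=\omega p(\Theta+2)$. It is commutative modulo $2$. After a specialization $R\to\cO$ it acts on $\C_2((\omega))$, because $\Theta$ multiplies each $\omega^j$ by an even integer.

Consider a linear system over $\cD$ in unknowns $U_0,\dots,U_r$. Suppose that, by inverting a matrix over $\cD$, we can express $U_1,\dots,U_r$ in terms of $U_0$, and that what remains is a single equation $LU_0=0$ with
\begin{equation}\label{Lead}
L\equiv (\text{unit})\cdot\Theta(\Theta-M) \bmod \omega.
\end{equation}
We have $R[[\Theta]]=R[[\Theta]]\,\Theta(\Theta-M)\oplus R\oplus R\Theta$. Induction on powers of $\omega$ gives $\cD=\cD L\oplus R[[\omega]]\oplus R[[\omega]]\nabla$. Hence there are unique $A,B\in\omega R[[\omega]]$ such that
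\[ L=(\text{unit})\cdot\bigl(\Theta(\Theta-M)-A\nabla-B\bigr). \]
The same uniqueness holds modulo $2$. The left $\cD$-module $\cM$ generated by the $U_i$, subject to the system, is free over $R[[\omega]]$ with basis $U_0,\nabla U_0$.

Multiplying the unknown by the formal series $\exp(-\frac12\int A\,d\sigma/\sigma)$ removes the first order term. So, after any specialization, the solutions of the system in $\C_2((\omega))$ correspond bijectively and linearly to those of $E(M/2,Q)$, where
\begin{equation}\label{Liou}
Q=B+A^2/4-\dot A/2.
\end{equation}
We call $Q$ the \emph{descended potential}. It is integral if $A\equiv0\bmod 2$.

\begin{lemma}\label{Mod4}
Let $P\in\sigma R[[\sigma]]$ have even and odd parts $P_+$ and $P_-$. Let $m,l\in R[[\sigma]]$ be odd series, and suppose that $u=U_0+(m+l\nabla)U_0$ satisfies
\[ \Theta(\Theta-M)u\equiv Pu \bmod 4 \]
in $R((\sigma))\otimes_{R[[\omega]]}\cM$. Then $A\equiv0\bmod 2$, and
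\[ Q\equiv P_++P_-^2-\theta_\sigma(P_-m)\bmod 4. \]
In particular $Q_c$ is congruent to the coefficient of $\sigma^{2c}$ in $P_++P_-^2$ modulo $2$ for all $c$, and modulo $4$ for even $c$.
\end{lemma}

\begin{proof}
We have $\nabla^2U_0=(\nu^2+B)U_0+A\nabla U_0$, and therefore
\[ \nabla^3U_0=\bigl(\dot B+A(\nu^2+B)\bigr)U_0+(\nu^2+B+\dot A+A^2)\nabla U_0. \]
The even part of the hypothesis says that $A\equiv P_-l$ and $B-P_+\equiv P_-m$ modulo $4$. In the odd part, the coefficients of $\nabla U_0$ and of $U_0$ give, modulo $4$,
\begin{align}
\ddot l+2\dot m+(m+2\dot l)A+l(B-P_++\dot A+A^2)&\equiv0,\label{R1}\\
\ddot m+m(B-P_+)+2\dot l(\nu^2+B)+l\bigl(\dot B+A(\nu^2+B)\bigr)&\equiv P_-.\label{R2}
\end{align}
Since $m$ and $l$ are odd series, $\ddot m\equiv m$ and $\ddot l\equiv l$ modulo $4$, and $\dot m\equiv m\bmod 2$. Since $A$ and $B$ are even series, $\dot A\equiv\dot B\equiv0\bmod 2$.

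Modulo $2$, \eqref{R1} reads $l(1+A^2)\equiv0$. So $l$ and $A$ are divisible by $2$. Now \eqref{R1} and \eqref{R2} reduce to $l\equiv2m$ and $m+P_-m^2\equiv P_-$ modulo $4$. Thus $A=2P_-m+4C$ for an even series $C$, and \eqref{Liou} gives
\[ Q\equiv P_++P_-m+P_-^2m^2-\theta_\sigma(P_-m)\equiv P_++P_-^2-\theta_\sigma(P_-m)\bmod 4. \qedhere\]
\end{proof}

In the next two propositions we take the coefficients of the given equation to be indeterminates. The coefficients of the descended potential are then \emph{universal}. This means that they are $2$-adic limits of polynomials over $\Z_2$ in these indeterminates, except that in Proposition \ref{Odd} we also invert $b_1$ and allow power series in $t_0,t_1$. It follows that they lie in any complete field containing the given coefficients, and that they vary analytically with them.

\subsection{Descent, case $N$ even}

\begin{proposition}\label{Even}
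Let $N\neq0$ be even and let $P=\sum_{c\geq1}P_c\sigma^c\in\cO[[\sigma]]$. There is a universal $Q'\in\omega\cO[[\omega]]$ such that $\theta_\sigma(\theta_\sigma-N)u=Pu$ is apparent if and only if $E(N/2,Q')$ is. It satisfies:
\begin{itemize}
\item[(1)] $Q'_1\equiv P_2+P_1^2$ and $Q'_3\equiv P_6+P_3^2$ modulo $2$.
\item[(2)] $Q'_2\equiv P_4+2P_1P_3$ and $Q'_4\equiv P_8+2P_1P_7+2P_3P_5$ modulo $4$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $M=N$ and write $u=U_0+\sigma U_1$. The equation becomes
\[ \bigl(\Theta(\Theta-M)-P_+\bigr)U_0=\sigma P_-U_1,\qquad \bigl((\Theta+1)(\Theta+1-M)-P_+\bigr)U_1=\sigma^{-1}P_-U_0. \]
The operator on the left of the second equation is a unit of $\cD$. Eliminating $U_1$ gives \eqref{Lead}, since $\omega$ divides $\sigma P_-$. Now apply Lemma \ref{Mod4}.
\end{proof}

\subsection{Descent, case $N$ odd}

When $N$ is odd the two exponents have different parities, and we descend along the fourth power map instead. Let $\theta=\theta_\xi$, and consider an equation
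\begin{equation}\label{OddEq}
\tfrac12\theta(\theta-N)u=(F+2F^*\theta)u,\qquad F,F^*\in\xi\cO[[\xi]],
\end{equation}
such that
\begin{equation}\label{OddHyp}
F\equiv t_0\xi+a\xi^2+b_0\xi^3,\qquad F+2F^*\equiv t_1\xi+a\xi^2+b_1\xi^3 \pmod 4,
\end{equation}
with $t_0,t_1\in\fm$, $a\in\cO$ and $b_0,b_1\in\cO^\times$. Note that $t_0\equiv t_1\bmod 2$.

\begin{proposition}\label{Odd}
Let $N\geq5$ be odd. There is a universal $Q'\in\omega\cO[[\omega]]$ such that \eqref{OddEq} is apparent if and only if $E(\varphi(N),Q')$ is. It satisfies:
\begin{itemize}
\item[(1)] $\min(v(Q'_1),1)=\min(v(t_0),1)$, and $Q'_3$ is a unit.
\item[(2)] If $v(t_0)\geq1$, then $Q'_2\equiv2ab_0b_1$ and $Q'_4\equiv0$ modulo $4$.
\end{itemize}
\end{proposition}

\begin{proof}
The substitution $u=\xi^Nu'$ replaces $N$ by $-N$ and exchanges the subscripts $0$ and $1$ in \eqref{OddHyp}. Allowing $N$ to be negative, we may therefore assume $N\equiv1\bmod 4$. Then $M=(N+3)/2$ is even and nonzero, and $|M/2|=\varphi(|N|)$.

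Put $\sigma=\xi^2$ and $u=u_+(\sigma)+\xi^{-3}u_-(\sigma)$. Let $\alpha(\Theta)=\Theta(2\Theta-N)$ and $\beta(\Theta)=(2\Theta-3)(\Theta-M)$. Then \eqref{OddEq} becomes
\begin{equation}\label{Sys}
\begin{aligned}
\alpha(\Theta)u_+&=a\sigma u_++(t_1\sigma^{-1}+b_1)u_-+4(\sigma G_1u_++\sigma^{-1}G_2u_-),\\
\beta(\Theta)u_-&=a\sigma u_-+(t_0\sigma^2+b_0\sigma^3)u_++4(\sigma G_3u_-+\sigma^2G_4u_+),
\end{aligned}
\end{equation}
with $G_i\in\cO[[\sigma]]+\cO[[\sigma]]\Theta$. We now regard $a,b_0,b_1,t_0,t_1$ and the coefficients of the $G_i$ as independent indeterminates. Let $R_0$ be the $2$-adic completion of the ring generated by $a,b_0,b_1^{\pm1}$ and the coefficients of the $G_i$, and let $R=R_0[[t_0,t_1]]$.

Write $u_+=U_0+\sigma^{-1}U_1$ and $u_-=U_2+\sigma U_3$. Separating parities gives four equations over $\cD$, whose matrix modulo $2$ is
\[
\begin{pmatrix}
\Theta&a&b_1&t_1\\
a\omega&\Theta+1&t_1&b_1\omega\\
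t_0\omega&b_0\omega&\Theta&a\omega\\
b_0\omega&t_0&a&\Theta+1
\end{pmatrix}.
\]
Delete the first column and the third row. The remaining matrix has determinant $b_1$ modulo $(2,t_0,t_1,\omega,\Theta)$, so the corresponding matrix over $\cD$ is invertible. We use it to eliminate $U_1,U_2,U_3$. Modulo $\omega$ alone, the first column of the system is $(\alpha,0,0,0)$ and the third row is $(0,0,\beta,0)$. Thus $L\equiv\beta\gamma\alpha\bmod\omega$, where $\gamma\in R[[\Theta]]$ is congruent to $b_1^{-1}$ modulo $(2,t_0,t_1,\Theta)$. So \eqref{Lead} holds. Let $Q'$ be the descended potential.

We first calculate modulo $2$. There $L$ is a unit times the determinant of the displayed matrix. This determinant is $\Theta^4+\Theta^2+G$, where
\[ G=(b_1t_0+t_0^2t_1^2)\,\omega+(a^2+b_1t_0+b_0t_1)^2\omega^2+(b_0b_1)^2\omega^3. \]
It factors as $(\Theta^2+1+S)(\Theta^2+S)$ with $S=G+G^2+G^4+\cdots$, and the first factor is a unit. Hence $A\equiv0$ and $B\equiv S$ modulo $2$. So $Q'$ is integral, and
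\[ Q'\equiv G+(S+A/2)^2\bmod 2. \]
This proves (1). It also shows that $Q'_2$ and $Q'_4$ are squares modulo $2$. An element $s^2+2s'$ of $R$ differs from its value at $t_0=t_1=0$ by an element of $(2,t_0,t_1)^2$. If $v(t_0)\geq1$, this ideal specializes into $4\cO$. It is therefore enough to prove (2) for $t_0=t_1=0$, over the ring $R_0$.

In that case, eliminating $u_-$ from \eqref{Sys} gives
\[ (\beta-a\sigma)(\alpha-a\sigma)u_+\equiv b_0b_1\sigma^3u_+\bmod 4. \]
Since $N\equiv1\bmod4$, we have $\beta\alpha\equiv-\Theta(\Theta-M)$ and $\alpha(\Theta)+\beta(\Theta+1)\equiv M-1$ modulo $4$. Hence
\[ \Theta(\Theta-M)u_+\equiv\bigl((1-M)a\sigma+a^2\sigma^2-b_0b_1\sigma^3\bigr)u_+\bmod 4. \]
The second row of the system shows that $U_1\in\omega\cM+4\cM$. So, modulo $4$, $u_+$ has the form required in Lemma \ref{Mod4}. That lemma gives $Q'_2\equiv2ab_0b_1$ and $Q'_4\equiv0$ modulo $4$.
\end{proof}

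\subsection{Descent in families}

We use two standard consequences of the theory of Newton polygons. Let $g$ be a bounded nonconstant analytic function on an open disc $\Delta\subset\C_2$.
\begin{itemize}
\item[(a)] The image $g(\Delta)$ is an open disc. In particular, if $|g(\lambda')|<|g(\lambda)|$ for some $\lambda,\lambda'$, then $g$ takes every value of absolute value at most $|g(\lambda)|$.
\item[(b)] Every open disc in $g(\Delta)$ is the image of an open disc in $\Delta$.
\end{itemize}
Both follow because $g=\sum g_i(\lambda-\lambda_0)^i$ maps the open disc of radius $r$ about $\lambda_0$ onto the open disc of radius $\sup_{i\geq1}|g_i|r^i$ about $g_0$.

\begin{definition}\label{Fam}
Let $1\leq\tau<4/3$. A \emph{family of slope $\tau$} on an open disc $\Delta$ is a series $Q=\sum_{c\geq1}Q_c\omega^c$ of analytic functions $Q_c\colon\Delta\to\cO$ such that:
\begin{itemize}
\item[(i)] $Q_1(\Delta)=\fm$, and $Q_3$ takes unit values.
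\item[(ii)] If $v(Q_1(\lambda))>4/3$, then $v(Q_2(\lambda))=\tau$ and $v(Q_4(\lambda))\geq2$.
\item[(iii)] Each $Q_c(\lambda)$ lies in the closure of $\Q_2(\pi,\lambda)$.
\end{itemize}
\end{definition}

\begin{proposition}\label{Step}
Let $Q$ be a family of slope $\tau$ on $\Delta$, and let $N\neq1,3$ be a positive integer. There is a family $Q'$ of slope $\tau'$ on a disc $\Delta'\subset\Delta$ such that:
\begin{itemize}
\item[(1)] For $\lambda\in\Delta'$, the equation $E(N,Q(\lambda))$ is apparent if and only if $E(\varphi(N),Q'(\lambda))$ is.
\item[(2)] If $N$ is even then $\frac43-\tau'=\frac12(\frac43-\tau)$. If $N$ is odd then $\tau'=\tau$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose $N$ is even. By (b), choose $\Delta'$ with $Q_1(\Delta')=\pi^4\fm$. Replace the variable of $E(N,Q)$ by $\pi^2\sigma$. We obtain the equation of Proposition \ref{Even}, with $P_c=\pi^{2c-6}Q_c$. On $\Delta'$ we have
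\[ P_1(\Delta')=\fm,\quad v(P_2)=\tau-\tfrac23,\quad v(P_3)=0,\quad v(P_5)\geq\tfrac43,\quad v(P_c)\geq2\ \text{ for } c=4\text{ and } c\geq6. \]
Thus $Q'_3$ is a unit, $Q'_4\equiv0\bmod4$, and
\[ Q'_1\equiv P_2+P_1^2\bmod 2,\qquad Q'_2\equiv2P_1P_3\bmod 4. \]
The values of $Q'_1$ lie in $\fm$ and have arbitrarily small valuation, so $Q'_1(\Delta')=\fm$ by (a). If $v(Q'_1)>4/3$, then $2v(P_1)=v(P_2)$, because $v(P_2)<1$. It follows that $v(Q'_2)=1+\frac12(\tau-\frac23)$, which is the asserted value of $\tau'$.

Suppose $N$ is odd. Choose $\Delta'$ with $Q_1(\Delta')=4\fm$, and replace the variable of $E(N,Q)$ by $2\xi$. We obtain \eqref{OddEq} with $F^*=0$ and $F=\sum2^{c-3}Q_c\xi^c$. By (ii), condition \eqref{OddHyp} holds with $t_0=t_1=Q_1/4$, $a=Q_2/2$ and $b_0=b_1=Q_3$. Proposition \ref{Odd}(1) and (a) give (i) for $Q'$. If $v(Q'_1)>4/3$ then $v(t_0)\geq1$, and Proposition \ref{Odd}(2) gives (ii) with $\tau'=\tau$.

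In both cases (iii) follows from universality.
\end{proof}

\section{The Main Theorem}

Let $k\equiv4,6\bmod8$. Put $N=\lfloor k/4\rfloor$ and $n=N-1$, so that $N$ is odd and $n$ is even. We begin with a formula for $T_3$, and then convert it into an equation of the form \eqref{OddEq}.

In the ring $\Q[x,y,z]/(x^2+y^2+z^2)$ put $X=x^2$, $Y=y^2$ and $Z=z^2=-X-Y$. Let
\[ \partial_1=-2\partial_X+\partial_Y,\quad\partial_2=\partial_X-2\partial_Y,\quad\partial_3=\partial_X+\partial_Y,\qquad \delta=yz\,\partial_1+xz\,\partial_2+xy\,\partial_3, \]
and let
\[ \mu=\mu_0+2\Bigl(\frac{\mu_1}{yz}+\frac{\mu_2}{xz}+\frac{\mu_3}{xy}\Bigr),\qquad (\mu_0,\mu_1,\mu_2,\mu_3)=\begin{cases}(1,0,-Z,-Y)&\text{if }k\equiv4\bmod 8,\\(5,3X,X,X)&\text{if }k\equiv6\bmod8.\end{cases} \]
Square brackets will mean the following: expand as if all symbols commuted, keep the terms which are even in each of $x,y,z$, and write the derivatives on the right. Define operators on the binary forms of degree $n$ in $X,Y$ by
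\[ H=\sum_{r\geq0}H_r,\qquad H_r=\frac3{16}\cdot\frac{(4/3)^r}{r!}\,[\mu\delta^r]. \]

\begin{lemma}\label{JL}
There is a nonzero rational number $C$ such that every eigenvalue of $CH$ is $a_3(f)$ for some newform $f\in S_k(\Gamma_0(8))$.
\end{lemma}

\begin{proof}
Let $D=\Q\langle\mathbf i,\mathbf j,\mathbf k\rangle$ be the quaternion algebra ramified at $2$ and $\infty$, and let $\fp$ be the maximal ideal of the maximal order of $D_2$. The group $D^\times$ acts by rotations on the part $V$ of degree $k/2-1$ of the ring above. This is the irreducible representation of dimension $k-1$. The group $\Gamma=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}/\{\pm1\}$ acts by even numbers of sign changes, and maps isomorphically to $(1+\fp)/(1+\fp^2)$. Let $\chi$ be the character by which it acts on $x$.

Consider the automorphic forms on $D^\times$ of weight $V$ and trivial central character which are unramified at the odd primes and transform by $\chi$ under $1+\fp$. The Hurwitz order has class number one, and its units surject onto the nonzero residues modulo $\fp$. So these forms are identified with $V^\chi$, which is
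\[ x\,\Q[X,Y]_n\ \text{ if }k\equiv4\bmod8,\qquad yz\,\Q[X,Y]_n\ \text{ if }k\equiv6\bmod 8. \]
The representations of $D_2^\times$ which occur are trivial on $1+\fp^2$ and nontrivial on $1+\fp$. Such representations correspond to supercuspidal representations of $\mathrm{GL}_2(\Q_2)$ of conductor $2^3$ \cite[\S56]{BH}. By the Jacquet--Langlands correspondence \cite[\S\S14--16]{JL}, every eigenvalue of $T_3$ on $V^\chi$ comes from a newform of weight $k$ on $\Gamma_0(8)$.

The Hurwitz quaternions of norm $3$ in $1+\fp^2$ are $\pm\mathbf i\pm\mathbf j\pm\mathbf k$. Up to a rational factor, $T_3$ is therefore the sum of the four $\Gamma$-conjugates of the half-turn $\rho$ about $(1,1,1)$. On $V^\chi$ this sum is $4\rho$ followed by the projection to $V^\chi$. We have $\rho x=-\frac13(x-2y-2z)$, and symmetrically for $y$ and $z$. Hence
\[ \rho X=-\tfrac13\bigl(X+\tfrac43\delta X\bigr),\qquad \rho Y=-\tfrac13\bigl(Y+\tfrac43\delta Y\bigr). \]
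Also $\rho x=-\frac13x\mu$ in the first case, and $\rho(yz)=\frac19yz\mu$ in the second. The lemma follows from Taylor's formula.
\end{proof}

Identify the forms of degree $n$ with $\Q[\xi]/(\xi^N)$ by sending $X^{n-i}Y^i/(n-i)!$ to $\xi^i$. With $\theta=\theta_\xi$, we have
\[ Y\partial_X=\xi,\qquad Y\partial_Y=\theta,\qquad X\partial_X=n-\theta,\qquad e:=X\partial_Y=-\xi^{-1}\theta(\theta-N). \]
More generally, let $p+p'=c+d$, and call $s=c-p$ the \emph{shift} of the monomial $X^pY^{p'}\partial_X^c\partial_Y^d$. Writing $(j)_d=j(j-1)\cdots(j-d+1)$, this monomial acts by
\begin{equation}\label{Mono}
\xi^i\longmapsto(i)_d\,(n-i-s)_p\,\xi^{i+s}.
\end{equation}
We use these formulas for all $i\geq0$. They define operators on power series which preserve the ideal $(\xi^N)$, and each of them is a polynomial over $\Z$ in $\xi,\theta,e$. Let $\lambda$ be an indeterminate, and let $\cU$ be the $2$-adic completion of the $\Z_2[\lambda]$-algebra generated by $\xi,\theta,e$. Since $\theta(\theta-N)=-\xi e$, we have
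\begin{equation}\label{Div}
\cU=\cU e+\Z_2\langle\lambda,\xi\rangle+\Z_2\langle\lambda,\xi\rangle\,\theta,
\end{equation}
where $\Z_2\langle\lambda,\xi\rangle$ is the $2$-adic completion of the polynomial ring.

\begin{proposition}\label{Hecke}
There are a sign and a rational number $c_0$ such that $H_\lambda=\pm H+c_0+2\lambda$ lies in $\cU$ and has the following property. There are $W\in\cU^\times$ and $F,F^*\in\xi\,\Z_2\langle\lambda,\xi\rangle$ with
\[ WH_\lambda=e+2\xi^{-1}(F+2F^*\theta), \]
and the congruences \eqref{OddHyp} hold with $t_0\equiv t_1\equiv\lambda$ and $a\equiv b_0\equiv b_1\equiv1$ modulo $2$.
\end{proposition}

\begin{proof}
\emph{Step 1: the terms $H_r$.} The term $H_0$ is a scalar. Next,
\[ H_1=\tfrac12(\mu_1\partial_1+\mu_2\partial_2+\mu_3\partial_3)=\pm(e-2X\partial_X)+\text{scalar}, \]
and this is the sign that we use in $H_\lambda$. Put $g=(X+Y)\partial_X-X\partial_Y$. Then
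\[ [\delta^2]=YZ\partial_1^2+XZ\partial_2^2+XY\partial_3^2=-\bigl[(2g-X\partial_X-Y\partial_Y)^2\bigr]=-4[g^2]+4(n-1)g-n(n-1). \]
Therefore
\begin{equation}\label{H2}
H_2=-\tfrac23\mu_0\bigl([g^2]-(n-1)g\bigr)+\tfrac23J+\text{scalar},
\end{equation}
where $J=\mu_1X\partial_2\partial_3+\mu_2Y\partial_1\partial_3+\mu_3Z\partial_1\partial_2$. In the two cases, $J$ is
\[ -(XY+Y^2)(4\partial_X^2-4\partial_X\partial_Y+\partial_Y^2)\quad\text{and}\quad 5X^2\partial_X^2-(8X^2+6XY)\partial_X\partial_Y+(3XY-4X^2)\partial_Y^2. \]
We also have $H_3=\frac2{27}[\mu\delta^3]$ and $H_4=\frac2{81}[\mu\delta^4]$. Since $[\delta^3]=6XYZ\partial_1\partial_2\partial_3$, and since $(\delta X)^2\equiv X^2$ and $(\delta Y)^2\equiv Y^2$ modulo $2$, we get the coefficientwise congruences
\begin{equation}\label{H34}
H_3\equiv0,\qquad H_4\equiv2(X^4\partial_X^4+Y^4\partial_Y^4)\pmod4.
\end{equation}
For $r\geq5$ the coefficients of $H_r$ have valuation at least $2r-4-v(r!)$. This is at least $3$ and tends to infinity.

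Every monomial of shift at least $3$ in $H_3$ or $H_4$ has coefficient divisible by $8$. Indeed, such a monomial has $(c,p)=(3,0)$, $(4,1)$ or $(4,0)$, so $c-2p\geq2$. The coefficient of $\partial_X$ in $\delta$ is $x(y+z)-2yz$. To obtain the power $x^{2p}$ we must therefore choose the summand $-2yz$ at least twice, or at least once if we use a nonconstant term of $\mu$. Those terms of $\mu$ carry a factor $2$, so the coefficient in $[\mu\delta^r]$ is divisible by $4$ in either case.

\emph{Step 2: construction of $W$.} Modulo $2\cU$ we have $X^2\partial_X^2\equiv Y^2\partial_Y^2\equiv\theta^2+\theta$ and $X^4\partial_X^4\equiv Y^4\partial_Y^4$, and
\[ [g^2]\equiv\theta^2+\theta+\xi^2+e^2,\qquad g\equiv X\partial_X+\xi+e,\qquad J\equiv\theta^2+\theta+\theta e. \]
Choose $c_0$ to cancel the scalars in $H_0,H_1,H_2$. Since $n$ is even, we obtain
\[ H_\lambda\equiv W_2\,e+2(\lambda+\xi+\xi^2)\bmod4\cU,\qquad W_2=1+2(1+\theta+e). \]
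So $W_2H_\lambda\equiv e+2(\lambda+\xi+\xi^2)\bmod 4\cU$.

Suppose that $j\geq2$ and that $W_jH_\lambda\equiv e+B_j+A_j\theta\bmod2^j\cU$, with $A_j,B_j\in2\Z_2\langle\lambda,\xi\rangle$. By \eqref{Div}, the error is $2^j(we+B'+A'\theta)$ with $w\in\cU$ and $A',B'\in\Z_2\langle\lambda,\xi\rangle$. Then $W_{j+1}=(1-2^jw)W_j$ has the same property modulo $2^{j+1}$. In the limit we find $W\equiv W_2\bmod4$ with
\[ WH_\lambda=e+B+A\theta,\qquad A\equiv0,\quad B\equiv2(\lambda+\xi+\xi^2)\pmod4. \]
Put $F=\xi B/2$ and $F^*=\xi A/4$. It remains to show that, modulo $8$, the series $B$ and $B+NA$ are polynomials of degree at most $2$ in $\xi$ with the same linear coefficient.

\emph{Step 3: calculation modulo $8$.} Let $i=0$ or $N$, so that $e\xi^i=0$. Since $N$ is odd, $e$ acts as zero on power series modulo $2$. Hence
\begin{equation}\label{Mod8}
(B+iA)\xi^i=WH_\lambda\xi^i\equiv H_\lambda\xi^i+4\bigl((i+1)\lambda+i\xi+(i+1)\xi^2\bigr)\xi^i\bmod8.
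\end{equation}
By Step 1, no shift greater than $2$ survives modulo $8$. This gives the bound on the degree.

Consider the terms of shift $1$. In $H_3$ and $H_4$ their coefficients are divisible by $4$, by \eqref{H34}. They have $p+d\geq2$, so the factor $(i)_d(n-i-1)_p$ in \eqref{Mono} is even; when $p=d=1$ this uses that $n$ is even. So they contribute nothing modulo $8$. Neither does $\frac23J$, by the formulas for $J$. The part of shift $1$ in $[g^2]-(n-1)g$ is $2XY\partial_X^2-(n-1)Y\partial_X$, which sends $\xi^i$ to $(n-1-2i)\xi^{i+1}$. By \eqref{H2} and \eqref{Mod8}, the linear coefficient of $B+iA$ is thus congruent to
\[ \kappa(n-1-2i)+4i\bmod 8,\qquad\kappa=\mp\tfrac23\mu_0. \]
Since $2\kappa\equiv4\bmod8$, this is $\kappa(n-1)$ for both values of $i$.
\end{proof}

We can now prove Theorem \ref{Intro1}.

\begin{theorem}\label{Main}
Let $k\equiv4$ or $6\bmod8$ be positive. There exist a newform $f\in S_k(\Gamma_0(8))$ and a prime of $\Q(a_3(f))$ above $2$ whose ramification index is divisible by $2^{h(\lfloor k/4\rfloor)}$.
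\end{theorem}

\begin{proof}
Put $h=h(N)$. If $N\leq3$ then $h=0$, and Lemma \ref{JL} provides a newform. Assume $N\geq5$.

For $\lambda\in\fm$, consider \eqref{OddEq} with the series $F,F^*$ of Proposition \ref{Hecke}. Proposition \ref{Odd} replaces it by an equation $E(\varphi(N),Q')$. Here $t_0\equiv\lambda\bmod2$ and $a$ is a unit. By parts (1) and (2) of that proposition, together with (a), the series $Q'$ is a family of slope $1$ on $\fm$.

Apply Proposition \ref{Step} repeatedly, until the exponent reaches $N_*\in\{1,3\}$. We obtain a family $Q$ on a disc $\Delta\subset\fm$, of slope
\[ \tau=\frac43-\frac1{3\cdot2^h}. \]
For $\lambda\in\Delta$, the original equation is apparent if and only if $E(N_*,Q(\lambda))$ is.

By (b), choose $\Delta'\subset\Delta$ with $Q_1(\Delta')=\pi^4\fm$. We claim that $E(N_*,Q(\lambda))$ is apparent for some $\lambda\in\Delta'$. We use \eqref{Small}. If $N_*=1$, take a zero of $Q_1$. If $N_*=3$, the function $(Q_1/4)^3-Q_2(Q_1/4)+Q_3$ is a unit where $Q_1=0$, and has negative valuation where $4/3<v(Q_1)<2$. So it has a zero, by (a).

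Fix such a $\lambda$. Then \eqref{OddEq} has a solution $u=1+\cdots$, which means that $\bigl(e+2\xi^{-1}(F+2F^*\theta)\bigr)u=0$. The image of $u$ in $\C_2[\xi]/(\xi^N)$ is nonzero and is killed by $WH_\lambda$, hence by $H_\lambda$. By Lemma \ref{JL}, there are a newform $f$ and an embedding $K_f\hookrightarrow\C_2$ such that $\Q_2(\lambda)=\Q_2(a_3(f))$.

By Definition \ref{Fam}, the field $\Q_2(\pi,\lambda)$ contains the element $Q_2(\lambda)$, whose valuation is $\tau=(2^{h+2}-1)/(3\cdot2^h)$. So $2^h$ divides the ramification index of this field. Adjoining $\pi$ multiplies a ramification index by $1$ or $3$, so $2^h$ also divides the ramification index of $\Q_2(\lambda)$.
\end{proof}

\section{Application to Degrees of Hecke Fields}

It remains to find the usual size of $h(N)$.

\begin{lemma}\label{Count}
Let $0<\eta<1/6$. There is $c>0$ such that $h(N)\geq(\frac13-2\eta)\log_2X$ for all but $O_\eta(X^{1-c})$ positive integers $N\leq X$.
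\end{lemma}

\begin{proof}
The three branches of $\varphi$ are affine bijections from $2\Z$, $1+4\Z$ and $3+4\Z$ onto $\Z$. Fix a sequence of $m$ branches in which the first branch occurs $j$ times. The integers which follow this sequence form one residue class, of modulus $2^{2m-j}$. The total density of the classes with a given value of $j$ is $\binom mj2^{-m}$.

Take $m=\lfloor(\frac23-\eta)\log_2X\rfloor$, and keep the classes with $j\geq(\frac12-\eta)m$. By Hoeffding's inequality their total density is at least $1-\exp(-2\eta^2m)$. Each of their moduli is at most $2^{(3/2+\eta)m}\leq X^{1-\eta/2}$. So these classes contain all but $O_\eta(X^{1-c})$ of the integers $N\leq X$, for some $0<c\leq\eta/2$.

We may also assume $N\geq5X^{1-\eta/2}$. The first branch divides $N+1$ by at most $2$, and the other two divide it by at most $4$. So the first $m$ iterates of $N$ are all at least $4$, and the sequence has not yet stopped. Hence $h(N)\geq j\geq(\frac12-\eta)m$, which is at least $(\frac13-2\eta)\log_2X$ for large $X$.
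\end{proof}

\begin{theorem}
For every $\varepsilon>0$ there is $c>0$ such that, for all but $O_\varepsilon(X^{1-c})$ of the weights $k\leq X$ with $k\equiv4,6\bmod8$, some newform $f\in S_k(\Gamma_0(8))$ has $[K_f:\Q]\geq k^{1/3-\varepsilon}$.
\end{theorem}

\begin{proof}
We may assume $\varepsilon<1/3$. Apply Lemma \ref{Count} with $\eta=\varepsilon/2$. Each $N$ equals $\lfloor k/4\rfloor$ for at most two of the weights in question. Outside the exceptional set, Theorem \ref{Main} gives a newform with
\[ [K_f:\Q]\geq[\Q(a_3(f)):\Q]\geq2^{h(\lfloor k/4\rfloor)}\geq X^{1/3-\varepsilon}\geq k^{1/3-\varepsilon}. \qedhere\]
\end{proof}

\end{document}
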